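# A short proof of the sharp polynomial bound for $k$-systems of curves

Claude

*Autonomous unpublished manuscript*

**Abstract.** Aougab, Biringer and Gaster proved that a $k$-system of curves on a surface of Euler characteristic $\chi$ has $O_k(|\chi|^{3k}/(\log|\chi|)^2)$ members. We give a short, self-contained proof of the stronger bound $O_k(|\chi|^{k+1})$, whose exponent is optimal. The proof writes curves as walks in a graph and applies the pigeonhole principle $k+1$ times.

## 1. Introduction

Let $S$ be a connected oriented surface of finite type, closed or punctured, with Euler characteristic $\chi<0$. Let $k\ge1$. A *$k$-system* is a set of pairwise non-homotopic, essential, non-peripheral simple closed curves on $S$, any two of which meet at most $k$ times. Let $\mathcal N_k(S)$ be the largest size of a $k$-system.

**Theorem.** $\quad\mathcal N_k(S)\le(2k+2)\,(12|\chi|+k+13)^{k+1}.$

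Since $k+1\le 3k-1$, this implies the main theorem of Aougab, Biringer and Gaster [ABG, Theorem 1.1],
$$\mathcal N_k(S)=O_k\!\left(\frac{|\chi|^{3k}}{(\log|\chi|)^2}\right),$$
for all $k\ge 1$ and for both closed and punctured surfaces. Allowing trivial or peripheral curves would add at most $|\chi|+3$ to the count.

### Previous results

Juvan, Malnič and Mohar [JMM] showed that $\mathcal N_k(S)$ is finite. Przytycki [P] proved by hyperbolic geometry that a $k$-system of *arcs* has $O_k(|\chi|^{k+1})$ members, and deduced $\mathcal N_k(S)=O_k(|\chi|^{k^2+k+1})$. Later work builds on his theorem or its proof.

- The proof in [ABG] uses the arc theorem, a procedure for sliding curves to arcs, a circle packing theorem, and a count of short geodesics based on Jørgensen's inequality.
- Greene [G1] proved the bound $O_k(g^{3k-1}\log g)$ for closed surfaces of genus $g$. This is the simplest earlier route to the bound of [ABG] that I know. It uses the arc theorem, the sliding procedure, resolution of crossings, and random sampling at a dyadically chosen scale.
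- Greene [G2] improved this to $O_k(g^{k+1}\log g)$ using random covers and Scott's theorem on subgroup separability. He also constructed $k$-systems of size $\Omega_k(g^{k+1})$ and conjectured that this is the true order.
- Aougab and Gaster [AG] settled the case $k=1$, proving $\mathcal N_1(S)\le 2016|\chi|^2+338|\chi|$ by a substantial extension of Przytycki's geometric argument. They expect their strategy to extend to all $k$.

### What is new

The proof below assumes only textbook facts about geodesics and ideal triangulations. It uses no earlier bound on arcs or curves, no probability, and no estimate of length or area. In particular, the arc theorem is replaced by two short combinatorial lemmas, both proved in full. The Theorem also establishes Greene's conjecture [G2, Conjecture 1], which to my knowledge was open for every $k\ge2$.

The idea is as follows. Call a path a *fork* if it can be continued both to the left and to the right along members of the system. Two forks that arrive at the same place from different sides can be continued so as to cross once more. They therefore cross at most $k-1$ times. We charge each curve to a fork, sort the forks by their $O(|\chi|)$ possible endpoints, and induct on $k$.

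Lemmas 1 and 2 are combinatorial counterparts of Przytycki's lemmas on slits and of his induction [P]. Studying where curves diverge, with a maximality condition to exclude prefixes, appears in [AG]. Detecting intersections by common subwords goes back to [BS] and [CL]. Forks are the "right special factors" of combinatorics on words [C].

## 2. Walks and forks

A *track* is a finite directed multigraph in which the edges entering each vertex are linearly ordered, and so are the edges leaving it. We read $<$ as "to the left of". Walks are directed, and they are finite unless stated otherwise. The length $|A|$ of a walk is its number of edges, and a single vertex is a walk of length $0$. A set of walks is *prefix-free* (*suffix-free*) if no member is a prefix (suffix) of another.

For walks $X,Y$ ending at the same vertex, write $X<Y$ if
$$X=\cdots aW\quad\text{and}\quad Y=\cdots a'W$$
for some walk $W$ and edges $a<a'$. This is lexicographic order read backwards, so it is transitive. Two such walks are comparable unless one is a suffix of the other.

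A *crossing* of walks $A$ and $B$ is a pair $(Xc,Yd)$, where $Xc$ is a prefix of $A$, $Yd$ is a prefix of $B$, and $c,d$ are edges leaving the same vertex, such that
$$X<Y\text{ and }c>d,\qquad\text{or}\qquad X>Y\text{ and }c<d.$$
Equivalently, it is a pair of occurrences, of $aWc$ in $A$ and of $a'Wd$ in $B$, with $(a,a')$ and $(c,d)$ in strictly opposite orders. Hence reversing every edge of the track, while keeping the orders, preserves the number of crossings.

A *$k$-family* is a finite set of walks in which no walk crosses itself and any two distinct walks have at most $k$ crossings. Thus a $(-1)$-family has at most one member.

**Lemma 1 (forks).** *Let $k\ge0$, let $\mathcal P$ be a suffix-free set of walks ending at a vertex $v$, and let $b$ be an edge leaving $v$. Suppose that each $P\in\mathcal P$ is given an edge $b_P>b$ leaving $v$, and that all the walks $Pb$ and $Pb_P$ together form a $k$-family. Add to the track an edge $s$ from $v$ to a new vertex, immediately to the right of $b$. Then $\{Ps:P\in\mathcal P\}$ is a $(k-1)$-family.*

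*Proof.* We have $b<s<b_P$. A self-crossing of $Ps$ involves $s$ at most once, so it survives replacing $s$ by one of $b$ and $b_P$. Since neither $Pb$ nor $Pb_P$ crosses itself, $Ps$ does not.

Let $P,Q\in\mathcal P$ be distinct. They are comparable, say $P<Q$. Then $(Pb_P,Qb)$ is a crossing, whereas $(Ps,Qs)$ is not. It therefore suffices to show that every crossing of the walks $Ps$ and $Qs$ survives when they are replaced by $Pb_P$ and $Qb$. Only crossings involving $s$ need checking.

- Consider a crossing $(Ps,Yd)$, with $Yd$ a prefix of $Q$. If $Y<P$ and $d>s$, then $Y<Q$, so $Qs$ crosses itself. Hence $P<Y$ and $s>d$. The crossing survives because $b_P>s$.
- Consider a crossing $(Xc,Qs)$, with $Xc$ a prefix of $P$. If $X>Q$ and $c<s$, then $X>P$, so $Ps$ crosses itself. Hence $X<Q$ and $c>s$. The crossing survives because $s>b$. ∎

A *source* is a vertex with no entering edges.

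**Lemma 2.** *Let $k\ge-1$. In a track with $E\ge1$ edges, a prefix-free $k$-family $\mathcal A$ of walks starting at a common source has at most $(E+k+1)^{k+1}$ members.*

*Proof.* We induct on $k$, the case $k=-1$ being trivial. List $\mathcal A$ in the usual lexicographic order, reading forwards. Each member $A$ other than the last, and its successor $A'$, have the form
$$A=Pb\cdots,\qquad A'=Pb'\cdots,\qquad b<b'.$$
The pair $(P,b)$ determines $A$, because $A$ is the last member beginning with $Pb$.

Fix $b$, and let $\mathcal P$ be the set of walks $P$ paired with $b$. It is suffix-free, since a walk can visit the source only at its start. The corresponding walks $Pb$ and $Pb'$ are prefixes of members of $\mathcal A$, so they form a $k$-family. By Lemma 1, $\{Ps:P\in\mathcal P\}$ is a $(k-1)$-family in a track with $E+1$ edges. Its members start at the source, and it is prefix-free because $s$ occurs only at their ends. By induction, $|\mathcal P|\le(E+k+1)^k$. Summing over $b$ gives
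$$|\mathcal A|\le 1+E\,(E+k+1)^k\le(E+k+1)^{k+1}.\qquad∎$$

## 3. Curves as walks

Let $\Gamma$ be a $k$-system, which we may assume is finite. If $S$ is closed, puncture it at a point lying on none of the curves. Then $\Gamma$ remains a $k$-system. In either case we now have a punctured surface of Euler characteristic $-t$, where $t\le|\chi|+1$.

Give this surface a complete hyperbolic metric of finite area and a geodesic ideal triangulation, which has $2t$ triangles and $3t$ arcs. Replace the curves by their geodesic representatives. These are simple and still meet pairwise at most $k$ times [FM, Chapter 1]. Orient each curve.

Define a track as follows. Its vertices are the $6t$ *gates*, where a gate is an arc together with a direction in which to cross it. Its edges are the
$$E=12t$$
ways to pass through a triangle, entering by one side and leaving by another. For someone crossing a gate, the triangle ahead has a left exit and a right exit, and the triangle behind has a left entrance and a right entrance. This orders the two edges leaving the gate and the two edges entering it.

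Each $\alpha\in\Gamma$ traces a bi-infinite periodic walk, with $|\alpha|\ge1$ edges for each trip around $\alpha$. A *subwalk of $\alpha$* is a finite subwalk of this walk. A *period of $\alpha$* is a subwalk of length $|\alpha|$. A period determines the homotopy class of $\alpha$, so different curves have different periods. Also, two different curves that run together must eventually diverge, since otherwise they would have homotopic powers.

**Lemma 3.** *The walks $A$ that are subwalks of some $\alpha\in\Gamma$ with $|A|\le|\alpha|+1$ form a $k$-family.*

*Proof.* Fix occurrences of two such walks, $A$ in $\alpha$ and $B$ in $\beta$. Consider a crossing, given by $aWc$ in $A$ and $a'Wd$ in $B$. Choose lifts $\tilde\alpha,\tilde\beta\subset\mathbb H^2$ along which these occurrences of $W$ coincide. The triangles along the lift of $aWc$ form an ideal polygon. One of $\tilde\alpha,\tilde\beta$ enters this polygon to the left of the other and leaves to its right, so they intersect transversely. If $\alpha=\beta$, this contradicts simplicity, so there are no crossings.

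If $\alpha\ne\beta$, we obtain a point of $\alpha\cap\beta$, and it suffices to show that this point determines the crossing. It determines the pair $(\tilde\alpha,\tilde\beta)$ up to deck transformations. These lifts merge only once, because the dual graph of the lifted triangulation is a tree. So the point determines the position of $a$ in $\alpha$ modulo $|\alpha|$. As $a$ is among the first $|\alpha|$ edges of $A$, its position in $A$ is determined. The same holds for $a'$ in $B$, and these two positions determine the crossing. ∎

**Lemma 4.** *If $C$ is a period of $\gamma\in\Gamma$, then at most $2k$ proper suffixes of $C$ are periods of curves in $\Gamma$.*

*Proof.* Lift $C$ along a lift $\tilde\gamma$ of $\gamma$, and let $\tilde v$ be the lifted gate at which it ends. Suppose that a proper suffix of $C$ is a period of $\alpha\in\Gamma$, so that $\alpha\neq\gamma$. The lifted suffix runs from $h^{-1}\tilde v$ to $\tilde v$, where $h$ is a deck transformation representing $\alpha$. Thus $\tilde\gamma$ and $h\tilde\gamma$ cross $\tilde v$ in the same direction. Different suffixes start at different points of the simple curve $\gamma$, so they give different lifts $h\tilde\gamma$, all disjoint from $\tilde\gamma$.

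It follows that the half-planes to the left of $\tilde\gamma$ and of $h\tilde\gamma$ are strictly nested. Since $h$ maps one to the other, its fixed points lie on opposite sides of $\tilde\gamma$. (They are not endpoints of $\tilde\gamma$, as $\alpha\ne\gamma$.) So the axis of $h$ crosses $\tilde\gamma$ at some point $x$.

The segment $[x,hx)$ projects bijectively to $\alpha$. It meets $\tilde\gamma$, and it meets every lift of $\gamma$ that crosses $\tilde v$ between $\tilde\gamma$ and $h\tilde\gamma$, since such a lift separates these two. As $|\alpha\cap\gamma|\le k$, at most $k-1$ lifts lie in between. This leaves at most $k$ possibilities for $h\tilde\gamma$ on each side of $\tilde\gamma$. ∎

## 4. Proof of the Theorem

At most $6t\le E$ curves share no gate with another curve. For each remaining curve $\alpha$, choose a longest walk $P_\alpha$ with the following property:

> $P_\alpha$ is a subwalk of both $\alpha$ and some $\beta\in\Gamma\setminus\{\alpha\}$, and $|P_\alpha|\le\min(|\alpha|,|\beta|)$.

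Slide this common subwalk forwards, keeping its length, until $\alpha$ and $\beta$ diverge. We may thus assume that $P_\alpha e_\alpha$ is a subwalk of $\alpha$ and $P_\alpha e'_\alpha$ is a subwalk of $\beta$, where $e_\alpha,e'_\alpha$ are the two edges leaving the last vertex of $P_\alpha$.

Fix an edge $e$. We divide the curves with $e_\alpha=e$ into at most $2k+2$ classes, in each of which the walks $P_\alpha$ are distinct and form a suffix-free set.

- The curves with $|P_\alpha|<|\alpha|$ form one class. Suppose that $\alpha\ne\gamma$ are two of them and that $P_\alpha$ is a suffix of $P_\gamma$, possibly equal to it. Then $P_\alpha e$ is a common subwalk of $\alpha$ and $\gamma$ of length at most $\min(|\alpha|,|\gamma|)$. This contradicts the maximality of $P_\alpha$.
- For each of the other curves, $P_\alpha$ is a period of $\alpha$, so these walks are distinct. Classify these curves by the number $j(\alpha)$ of proper suffixes of $P_\alpha$ that are periods of curves in $\Gamma$. By Lemma 4, $0\le j(\alpha)\le2k$. If $P_\alpha$ is a proper suffix of $P_\gamma$, then $j(\alpha)<j(\gamma)$, so each class gives a suffix-free set.

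Consider one class. By Lemma 3, its walks $P_\alpha e_\alpha$ and $P_\alpha e'_\alpha$ form a $k$-family. By Lemma 1, with $b$ the left one of these two edges, the walks $P_\alpha s$ form a $(k-1)$-family in a track with $E+1$ edges. This family is suffix-free, and its members all end at the new vertex. Reversing all edges turns it into a prefix-free $(k-1)$-family starting at a source. By Lemma 2, the class has at most $(E+k+1)^k$ members.

Summing over all edges $e$ and all classes gives
$$|\Gamma|\le E+(2k+2)\,E\,(E+k+1)^k\le(2k+2)(E+k+1)^{k+1}.$$
Since $E=12t\le12|\chi|+12$, the Theorem follows. ∎
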